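\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\db}{\overline{\partial}}
\newcommand{\detp}{{\det}'}

\title{Determinants of Higher Rank Laplacians on Compact Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

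\begin{abstract}
Let $E$ be a holomorphic vector bundle over a compact K\"ahler manifold $X$. Gillet and Soul\'e conjectured that the regularized determinant of the $\db$-Laplacian on sections of $E$ stays bounded above when the Hermitian metric on $E$ varies. We prove this conjecture in every rank when $X$ is a Riemann surface. The bound depends only on the surface and the rank, and it improves with the entropy of the Bergman function. We also show that the conjecture fails for every bundle when $\dim X\geq 2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ and let $E$ be a holomorphic vector bundle of rank $r\geq 1$ over $X$. A smooth Hermitian metric $h$ on $E$ determines the Laplacian $\Delta_h=\db^*\db$ on sections of $E$. Let $\lambda_1\leq\lambda_2\leq\dotsb$ be its nonzero eigenvalues. The function $\zeta(s)=\sum_j\lambda_j^{-s}$ has a meromorphic continuation that is regular at $0$, and the regularized determinant is
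\[
\detp\Delta_h=e^{-\zeta'(0)}.
\]

Gillet and Soul\'e conjectured that, for fixed $(X,\omega)$ and $E$,
\begin{equation}\label{eq: conjecture}
\sup_h\ \detp\Delta_h<\infty
\end{equation}
(see \cite{GS}). The question comes from Arakelov geometry. On an arithmetic surface, the determinant is the discrepancy between the Quillen metric, which the Riemann--Roch theorem computes, and the $L^2$ metric, which is used to produce small sections. Gillet and Soul\'e proved \eqref{eq: conjecture} for line bundles on Riemann surfaces with $h^0+h^1\leq2$, and for rotation invariant metrics on line bundles over the sphere. Berman \cite{B} proved it for all metrics on line bundles over the sphere, in the sharp form conjectured by Fang \cite{F}. These arguments write $h=e^{-u}h_0$ and reduce \eqref{eq: conjecture} to a Moser--Trudinger inequality for the scalar function $u$.

In higher rank there is no scalar potential. One case is nevertheless understood. If $E$ is a bundle on a Riemann surface with $H^0(X,E)=H^1(X,E)=0$, then \eqref{eq: conjecture} follows from the works of Narasimhan and Seshadri \cite{NS}, Quillen \cite{Q}, and Donaldson \cite{D1,D2}. It is a relative of the diamagnetic inequality for fermion determinants \cite{BFS}. To our knowledge, the conjecture has remained open for bundles of higher rank with nonzero cohomology.

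Now, let $X$ be a Riemann surface of genus $g$. Given an orthonormal basis $s_1,\dotsc,s_N$ of $H^0(X,E)$, the Bergman function of $(E,h)$ is the endomorphism $\sum_i\langle\cdot,s_i\rangle_h\,s_i$. We write $\rho_0=\sum_i|s_i|_h^2$ for its trace. We write $\rho_1$ for the same quantity for $E'=K_X\otimes E^*$, with the metric induced by $\omega$ and $h$. Our main theorem is the following.

\begin{thm}\label{thm: Main}
There is a constant $C_0$, depending only on the compact Riemann surface $(X,\omega)$, such that every Hermitian holomorphic vector bundle $(E,h)$ of any rank $r$ satisfies
\[
\log\detp\Delta_h\leq C_0r-\frac12\sum_{q=0}^1\int_X\rho_q\log\left(\frac{\rho_q}{(8g+12)r}\right)\omega .
\]
In particular, $\log\detp\Delta_h\leq Cr$ for a constant $C$ that depends only on $(X,\omega)$, and \eqref{eq: conjecture} holds for every holomorphic vector bundle over $X$.
\end{thm}

The last bound is stronger than the conjecture, since it is independent of the degree and the holomorphic structure of $E$. We do not claim that the constants are optimal, and we do not recover Berman's identification of the maximizer on the sphere. The factor $\frac12$, however, cannot be increased. This is seen on the symmetric powers of a positive bundle, where Theorem \ref{thm: Main} matches the asymptotics of Bismut and Vasserot \cite{BV1,BV2} (see Corollary \ref{cor: sym}).

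\begin{cor}
Suppose that $E$ admits a Griffiths-positive metric and set $N_k=h^0(X,\Sym^kE)$. As $H$ ranges over all Hermitian metrics on $\Sym^kE$,
\[
\sup_H\ \log\detp\Delta_H=-\tfrac12N_k\log k+O(N_k).
\]
\end{cor}

The proof also gives an inequality of Moser--Trudinger type in every rank (see Corollary \ref{cor: Moser}). For the trivial line bundle on the sphere, it is Moser's inequality \cite{M} with its critical exponent.

\begin{cor}
Fix bases of $H^0(X,E)$ and $H^0(X,E')$, with $N_0$ and $N_1$ elements, and let $\Psi_0$ and $\Psi_1$ be their Slater determinants. Let $\mathcal M$ be Donaldson's functional, normalized as in \eqref{eq: Donaldson}. Then there is a constant $C$ such that, for all $h$,
\[
\log\int_{X^{N_0}}|\Psi_0|_h^4+\log\int_{X^{N_1}}|\Psi_1|_h^4\leq2\mathcal M(h)+C.
\]
\end{cor}

Finally, a heat kernel argument shows that the restriction to Riemann surfaces is necessary (see Theorem \ref{thm: higher 2}). Thus \eqref{eq: conjecture} holds exactly when $n=1$.

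\begin{thm}\label{thm: higher}
If $n\geq2$, then $\sup_h\detp\Delta_h=\infty$ for every holomorphic vector bundle over $X$.
\end{thm}

One step in the proof of Theorem \ref{thm: Main} resembles the mechanism that Kim \cite{K} uses for Bergman kernels of higher rank, building on \cite{C,BBS}. In place of a scalar potential, he polarizes the metric and works with the resulting diastatic function. This gives holomorphic frames, called $K$-frames, in which the metric is approximately Gaussian and holomorphic sections can be estimated by Cauchy's formula. We work on the space of Cauchy--Riemann operators. There the diastatic function is exactly quadratic in every rank, by a theorem of Quillen. In a $K$-frame, the determinants of bundles without cohomology are described by an entire function of Gaussian growth, and $\detp\Delta_h$ appears in its first nonzero Taylor coefficient at $E\oplus E'$. We then use the Bergman space of $E$ to find a direction in which that coefficient is large. Two heat kernel computations are deferred to the appendices.

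\section{The Diastatic Function}

In Sections 2--5, $X$ is a compact Riemann surface. If $\omega=\sqrt{-1}\,\lambda\,dz\wedge d\overline z$, we set $|dz|^2=|d\overline z|^2=\lambda^{-1}$, so that $|\omega|=1$. We use Hilbert--Schmidt norms on tensors, and we write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm with respect to $\omega$.

Let $V$ be a smooth Hermitian vector bundle of rank $R$ and degree $R(g-1)$. The Cauchy--Riemann operators $D:\Omega^0(V)\to\Omega^{0,1}(V)$ form an affine space $\mathcal A$ over $\Omega^{0,1}(\End V)$. Each of them defines a holomorphic structure on $V$ and has index zero. We set
\[
\Det(D)=\begin{cases}\detp(D^*D)&\text{if $D$ is invertible,}\\0&\text{otherwise.}\end{cases}
\]
For $\epsilon>0$, let $\det_{>\epsilon}(D^*D)$ be the regularized product of the eigenvalues larger than $\epsilon$. We will use the following result.

\begin{thm}[\cite{Q}]\label{thm: Quillen}
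The function $D\mapsto\det_{>\epsilon}(D^*D)$ is smooth on the set where $\epsilon$ is not an eigenvalue of $D^*D$. Moreover, given $D_0\in\mathcal A$, there is a holomorphic function $\sigma$ on $\Omega^{0,1}(\End V)$ such that
\[
\Det(D_0+a)=|\sigma(a)|^2e^{-\phi(a)},\qquad\phi(a)=\frac1{2\pi}\|a\|^2 .
\]
\end{thm}

We will only need that $\sigma$ is holomorphic on complex affine lines. Geometrically, $e^{-\phi}$ is the Quillen metric on the determinant line bundle and $\sigma$ is its canonical section. The polarization of $\phi$ is $\psi(a,\overline{a'})=(a,a')/2\pi$, and so the diastatic function is
\[
-\phi(a)+\psi(a',\overline a)-\phi(a')+\psi(a,\overline{a'})=-\frac1{2\pi}\|a-a'\|^2.
\]
As in \cite{K}, the polarization produces a $K$-frame centered at any point.

\begin{lem}\label{lem: K-frame}
For every $D\in\mathcal A$, invertible or not, there is a holomorphic function $\sigma_D$ such that
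\[
\Det(D+a)=|\sigma_D(a)|^2e^{-\|a\|^2/2\pi}.
\]
\end{lem}

\begin{proof}
Write $D=D_0+a_1$ and set $\sigma_D(a)=\sigma(a_1+a)\,e^{-\psi(a,\overline{a_1})-\phi(a_1)/2}$.
\end{proof}

We draw two consequences. The first concerns extensions.

\begin{lem}\label{lem: extension}
Let $V=V_1\oplus V_2$ be an orthogonal decomposition, let $D_i$ be an invertible Cauchy--Riemann operator on $V_i$, and let $\beta\in\Omega^{0,1}(\Hom(V_2,V_1))$. Then
\[
\Det(D_1\oplus D_2+\beta)=e^{-\|\beta\|^2/2\pi}\Det(D_1)\Det(D_2).
\]
\end{lem}

\begin{proof}
Set $D=D_1\oplus D_2$. For $t\in\mathbb C$, the operator $D+t\beta$ is triangular, and hence invertible. It is unitarily conjugate to $D+|t|\beta$. By Lemma \ref{lem: K-frame}, the function $t\mapsto\log|\sigma_D(t\beta)|$ is harmonic and radial on $\mathbb C$, so it is constant. Compare its values at $0$ and $1$.
\end{proof}

The second consequence identifies $\detp$ at a point where $D$ is not invertible.

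\begin{defn}
Let $D\in\mathcal A$, and let $u_1,\dotsc,u_N$ and $v_1,\dotsc,v_N$ be orthonormal bases of $\ker D$ and $\ker D^*$. For $a\in\Omega^{0,1}(\End V)$, we denote by $T_D(a)$ the $N\times N$ matrix with entries $(au_i,v_j)$. If $N=0$, we set $\det T_D(a)=1$.
\end{defn}

\begin{prop}\label{prop: Taylor}
The function $t\mapsto t^{-N}\sigma_D(ta)$ is entire, and the square of its absolute value at $t=0$ is
\[
|\det T_D(a)|^2\,\detp(D^*D).
\]
\end{prop}

\begin{proof}
Choose $\epsilon>0$ below the first nonzero eigenvalue of $D^*D$, and set $D_t=D+ta$ for small real $t$. The spectral subspaces of $D_t^*D_t$ and $D_tD_t^*$ for the interval $[0,\epsilon]$ have dimension $N$. They have orthonormal bases $u_i(t)$ and $v_j(t)$ that depend smoothly on $t$ and equal $u_i$ and $v_j$ at $t=0$. Since $D_t$ maps the first subspace into the second,
\[
\Det(D_t)=\left|\det\big((D_tu_i(t),v_j(t))\big)_{i,j}\right|^2\,{\det}_{>\epsilon}(D_t^*D_t).
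\]
The identities $Du_i=0$ and $D^*v_j=0$ give $(D_tu_i(t),v_j(t))=t(au_i,v_j)+O(t^2)$. By Theorem \ref{thm: Quillen}, the last factor tends to $\detp(D^*D)$. Therefore
\[
\lim_{t\to0}t^{-2N}|\sigma_D(ta)|^2=|\det T_D(a)|^2\,\detp(D^*D).
\]
Since $\sigma_D(ta)$ is an entire function of $t$, the proposition follows.
\end{proof}

\section{Bundles without Cohomology}

In this section, we will bound $\Det$ on all of $\mathcal A$. The ingredients are classical, but we need a bound that is uniform in the holomorphic structure and exponential in the rank.

Let $E$ be a holomorphic vector bundle with a reference metric $h_0$. Donaldson's functional \cite{D1} is determined by $\mathcal M(h_0)=0$ and
\begin{equation}\label{eq: Donaldson}
\frac d{dt}\mathcal M(h_t)=\int_X\tr\left(h_t^{-1}\dot h_t\left(\frac{\sqrt{-1}}{2\pi}F_{h_t}+\frac12c_1(T_X,\omega)\Id\right)\right),
\end{equation}
where $F_h$ is the Chern curvature and $c_1(T_X,\omega)$ is the Chern form of $\omega$. If $\xi$ is self-adjoint for $h_0$ and $h_t=h_0e^{t\xi}$, then
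\begin{equation}\label{eq: convex}
\frac{d^2}{dt^2}\mathcal M(h_t)=\frac1{2\pi}\|\db\xi\|^2_{h_t}\geq0.
\end{equation}
Fix bases of $H^0(X,E)$ and $H^0(X,E')$, and let $G_0(h)$ and $G_1(h)$ be their Gram matrices. The anomaly formula \cite{BGS} (see also \cite{D2}) states that
\begin{equation}\label{eq: anomaly}
\log\detp\Delta_h=\log\det G_0(h)+\log\det G_1(h)-\mathcal M(h)+c,
\end{equation}
where $c$ does not depend on $h$.

Choose a holomorphic line bundle $S$ with $S^2\cong K_X$, and give it the metric induced by $\omega$. The next proposition is proved in Appendix A.

\begin{prop}\label{prop: flat}
There is a constant $C_0=C_0(X,\omega)$ with the following property. If $\mathcal F$ is a flat unitary bundle of rank $R$ and $H^0(X,S\otimes\mathcal F)=0$, then the Laplacian of $S\otimes\mathcal F$ satisfies $\log\detp\Delta\leq C_0R$.
\end{prop}

\begin{thm}\label{thm: index zero}
For every Hermitian bundle $V$ of rank $R$ and degree $R(g-1)$, and every $D\in\mathcal A$,
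\[
\Det(D)\leq e^{C_0R}.
\]
\end{thm}

\begin{proof}
We may assume that $D$ is invertible, and we argue by induction on $R$. Give $V$ the holomorphic structure defined by $D$. Every holomorphic subbundle $V_1$ has $H^0(X,V_1)=0$, so $\deg V_1\leq(g-1)\rk V_1$ by Riemann--Roch.

Suppose that equality holds for some $V_1$ with $0<\rk V_1<R$. Then $H^1(X,V_1)=0$, and the long exact sequence shows that $V/V_1$ has no cohomology either. With respect to $V=V_1\oplus V_1^\perp$, the operator $D$ has the form in Lemma \ref{lem: extension}. That lemma and the induction hypothesis give the result.

Otherwise $V$ is stable, and $V\otimes S^{-1}$ is stable of degree zero. By the theorem of Narasimhan and Seshadri \cite{NS}, $V$ has a metric $h_0$ for which it is isometric to $S\otimes\mathcal F$, with $\mathcal F$ flat and unitary. For this metric,
\[
\frac{\sqrt{-1}}{2\pi}F_{h_0}+\frac12c_1(T_X,\omega)\Id=0.
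\]
The given metric on $V$ can be written as $h=h_0e^\xi$. Then \eqref{eq: Donaldson} and \eqref{eq: convex} give $\mathcal M(h)\geq0$. There are no Gram matrices in \eqref{eq: anomaly}, so $\Det(D)=\detp\Delta_h\leq\detp\Delta_{h_0}$. Now apply Proposition \ref{prop: flat}.
\end{proof}

In a $K$-frame, this bound passes to the operators that are not invertible.

\begin{cor}\label{cor: Cauchy}
For every $D\in\mathcal A$ and $a\in\Omega^{0,1}(\End V)$,
\[
|\det T_D(a)|^2\,\detp(D^*D)\leq\exp\left(C_0R+\frac1{2\pi}\|a\|^2\right).
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem: K-frame} and Theorem \ref{thm: index zero}, the right side bounds $|t^{-N}\sigma_D(ta)|^2$ on the circle $|t|=1$. The claim follows from the maximum principle and Proposition \ref{prop: Taylor}.
\end{proof}

\section{Construction of Perturbations}

To use Corollary \ref{cor: Cauchy}, we need a perturbation $a$ of controlled norm for which $\det T_D(a)$ is large. In this section, we will construct one from the holomorphic sections of a Hermitian bundle $(E,h)$ of rank $r$. Nothing is assumed about the curvature of $h$.

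Let $s_1,\dotsc,s_N$ be an orthonormal basis of $H^0(X,E)$, with $N\geq1$, and set $\rho=\sum_i|s_i|^2$. The Slater determinant of this basis is the section
\[
\Psi(x_1,\dotsc,x_N)=\sum_{\pi\in S_N}\sgn(\pi)\,s_{\pi(1)}(x_1)\otimes\dotsb\otimes s_{\pi(N)}(x_N)
\]
of $E^{\boxtimes N}$ over $X^N$. Integrals over $X^N$ are taken with respect to the product of the measures $\omega$.

\begin{defn}
For a smooth section $b$ of $E^*\otimes E^*$, we set
\[
P(b)=\det\left(\int_Xb(s_i,s_j)\,\omega\right)_{i,j}.
\]
We also set $I(E,h)=\frac1{N!}\int_{X^N}|\Psi|^4$. If $H^0(X,E)=0$, we set $P(b)=I(E,h)=1$.
\end{defn}

The polynomial $P$ only sees the pairing of $b$ with the finite dimensional space
\[
W=\operatorname{span}\{s_i\otimes s_j\}\subseteq H^0(X,E\otimes E).
\]
Because $X$ is a curve, the dimension of $W$ grows only linearly in $N$.

\begin{lem}\label{lem: dimension}
We have $\dim W\leq(2g+2)rN$.
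\end{lem}

\begin{proof}
A globally generated bundle $G$ on $X$ satisfies $h^0(G)\leq\rk G+\deg G$. Indeed, suitable sections give an injection $\mathcal O^{\oplus\rk G}\to G$ whose cokernel is a torsion sheaf of length $\deg G$.

Let $F\subseteq E$ be the subsheaf generated by the $s_i$. It is locally free of rank $m\leq\min(r,N)$, and $h^0(F)=N$. Riemann--Roch gives $\deg F\leq N+m(g-1)$. The bundle $F\otimes F$ is globally generated, and $W\subseteq H^0(X,F\otimes F)$. Hence
\[
\dim W\leq m^2+2m\deg F\leq2mN+(2g-1)m^2\leq(2g+2)rN.\qedhere
\]
\end{proof}

\begin{prop}\label{prop: perturbation}
There is a smooth section $b$ of $E^*\otimes E^*$ such that $\|b\|^2=N$ and
\[
|P(b)|^2\geq\big((2g+3)r\big)^{-N}I(E,h).
\]
\end{prop}

\begin{proof}
Let $e_1,\dotsc,e_d$ be an orthonormal basis of $W$. For $\xi\in\mathbb C^d$, define
\[
b_\xi(v,v')=\sum_\alpha\xi_\alpha\langle v\otimes v',e_\alpha\rangle
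\qquad\text{and}\qquad
\ell_\xi(w)=\sum_\alpha\xi_\alpha(w,e_\alpha),\quad w\in W.
\]
Then $\|b_\xi\|=|\xi|$ and $\int_Xb_\xi(s_i,s_j)\,\omega=\ell_\xi(s_i\otimes s_j)$. Expanding the determinant gives
\[
P(b_\xi)=\frac1{N!}\,\ell_\xi^{\otimes N}(\Phi),\qquad
\Phi=\sum_{\pi,\pi'\in S_N}\sgn(\pi\pi')\bigotimes_{m=1}^N\big(s_{\pi(m)}\otimes s_{\pi'(m)}\big).
\]
The tensor $\Phi\in W^{\otimes N}$ is symmetric. As a section over $X^N$, it is $\Psi\otimes\Psi$ with the factors reordered. So its norm in $W^{\otimes N}$ satisfies $\|\Phi\|^2=\int_{X^N}|\Psi|^4$.

Let the $\xi_\alpha$ be independent standard complex Gaussian variables. Wick's formula gives $\mathbb E|\ell_\xi^{\otimes N}(\Phi)|^2=N!\,\|\Phi\|^2$ for any symmetric tensor $\Phi$. Thus
\[
\mathbb E|P(b_\xi)|^2=I(E,h).
\]
On the other hand, $P$ is homogeneous of degree $N$, and
\[
\mathbb E|\xi|^{2N}=d(d+1)\dotsb(d+N-1)\leq(d+N)^N.
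\]
It follows that $\max_{|\xi|=1}|P(b_\xi)|^2\geq(d+N)^{-N}I(E,h)$. Take a maximizer $\xi$ and set $b=\sqrt N\,b_\xi$. Lemma \ref{lem: dimension} gives $(d+N)/N\leq(2g+3)r$, which completes the proof.
\end{proof}

We next bound $I(E,h)$ from below in terms of the Bergman function.

\begin{lem}\label{lem: entropy}
We have $\displaystyle\log I(E,h)\geq\int_X\rho\log\rho\ \omega-N$.
\end{lem}

\begin{proof}
By orthonormality, $p=|\Psi|^2/N!$ is a probability density on $X^N$, and each of its marginals is $\rho/N$. By Jensen's inequality and the nonnegativity of the entropy of $p$ relative to the product of its marginals,
\[
\log\int_{X^N}p^2\geq\int_{X^N}p\log p\geq N\int_X\frac\rho N\log\frac\rho N\ \omega=\int_X\rho\log\rho\ \omega-N\log N.
\]
Now use $I(E,h)=N!\int p^2$ and $N!\geq N^Ne^{-N}$.
\end{proof}

\section{Global Upper Bound}

We now combine the previous two sections. Let $(E,h)$ be any Hermitian holomorphic bundle of rank $r$, and give $E'=K_X\otimes E^*$ the induced metric $h'$. Set $N_0=h^0(E)$ and $N_1=h^0(E')$.

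We identify $\Omega^{0,1}(E')$ isometrically with $\Omega^{1,1}(E^*)$. The Hodge star
\[
\star:\Omega^0(E)\to\Omega^{0,1}(E'),\qquad\star s=\langle\cdot,s\rangle_h\,\omega,
\]
is an antilinear isometry that conjugates $\db^*\db$ on $E$ to $\db\,\db^*$ on $E'$. In particular,
\begin{equation}\label{eq: Serre}
\detp\Delta_{h'}=\detp\Delta_h,
\end{equation}
and $\star$ maps $H^0(X,E)$ onto the harmonic $(0,1)$-forms with values in $E'$. Since $K_X\otimes(E')^*=E$ isometrically, the roles of $E$ and $E'$ can be exchanged.

\begin{thm}\label{thm: Main 2}
With $C_0$ as in Proposition \ref{prop: flat},
\[
(\detp\Delta_h)^2\,I(E,h)\,I(E',h')\leq e^{2C_0r}\left(e^{1/2\pi}(2g+3)r\right)^{N_0+N_1}.
\]
\end{thm}

\begin{proof}
The orthogonal direct sum $V=E\oplus E'$ has rank $2r$ and degree $2r(g-1)$. Let $D=\db_E\oplus\db_{E'}$. By \eqref{eq: Serre}, $\detp(D^*D)=(\detp\Delta_h)^2$.

Let $b_0$ and $b_1$ be the bilinear forms that Proposition \ref{prop: perturbation} provides for $E$ and $E'$. We take $b_q=0$ if $N_q=0$. Define
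\[
a_0\in\Omega^{0,1}(\Hom(E,E')),\quad a_0s=b_0(s,\cdot)\,\omega,
\qquad
a_1\in\Omega^{0,1}(\Hom(E',E)),\quad a_1s'=b_1(s',\cdot)\,\omega,
\]
and set $a=a_0+a_1$. Then $\|a\|^2=\|b_0\|^2+\|b_1\|^2=N_0+N_1$.

Let $\{s_i\}$ and $\{s_i'\}$ be the orthonormal bases of $H^0(X,E)$ and $H^0(X,E')$ used to define $P$. Together they form an orthonormal basis of $\ker D$, and their images under $\star$ form an orthonormal basis of $\ker D^*$. The forms $as_i$ and $\star s_j$ take values in $E'$, while $as_i'$ and $\star s_j'$ take values in $E$. So $T_D(a)$ is block diagonal, and its blocks have entries
\[
(as_i,\star s_j)=\int_Xb_0(s_i,s_j)\,\omega\qquad\text{and}\qquad(as_i',\star s_j')=\int_Xb_1(s_i',s_j')\,\omega.
\]
Corollary \ref{cor: Cauchy} now reads
\[
(\detp\Delta_h)^2\,|P(b_0)|^2\,|P(b_1)|^2\leq\exp\left(2C_0r+\frac{N_0+N_1}{2\pi}\right).
\]
The theorem follows from the lower bounds for $|P(b_0)|$ and $|P(b_1)|$ in Proposition \ref{prop: perturbation}.
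\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Main}]
Take logarithms in Theorem \ref{thm: Main 2} and apply Lemma \ref{lem: entropy} to $E$ and $E'$. Since $\int_X\rho_q\,\omega=N_q$, we obtain
\[
2\log\detp\Delta_h\leq2C_0r-\sum_{q=0}^1\int_X\rho_q\log\left(\frac{\rho_q}{e^{1+1/2\pi}(2g+3)r}\right)\omega.
\]
The first assertion follows because $e^{1+1/2\pi}<4$. For $A>0$ and $x\geq0$, we have $-x\log(x/A)\leq A/e$. This gives the second assertion, with $C=C_0+(8g+12)\Vol(X)/e$.
\end{proof}

\begin{cor}\label{cor: sym}
Suppose that $E$ admits a Griffiths-positive metric $h$, and set $N_k=h^0(X,\Sym^kE)$. Then
\[
\sup_H\ \log\detp\Delta_H=-\tfrac12N_k\log k+O(N_k),
\]
where $H$ ranges over all Hermitian metrics on $\Sym^kE$.
\end{cor}

\begin{proof}
Set $r_k=\rk\Sym^kE$. For large $k$, we have $H^1(X,\Sym^kE)=0$, and Riemann--Roch gives $N_k=r_k(k\deg E/r+1-g)$ with $\deg E>0$. By Jensen's inequality, the Bergman function of any metric $H$ satisfies
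\[
\int_X\rho_0\log\frac{\rho_0}{r_k}\ \omega\geq N_k\log\frac{N_k}{r_k\Vol(X)}=N_k\log k+O(N_k).
\]
So Theorem \ref{thm: Main} gives the upper bound. The lower bound is attained at $H=\Sym^kh$, for which $\log\detp\Delta_H=-\frac12N_k\log k+O(N_k)$ by the theorem of Bismut and Vasserot (\cite{BV1} for $r=1$, \cite{BV2} in general).
\end{proof}

\begin{cor}\label{cor: Moser}
Let $\Psi_0$ and $\Psi_1$ be the Slater determinants of fixed bases of $H^0(X,E)$ and $H^0(X,E')$. There is a constant $C$ such that, for all $h$,
\[
\log\int_{X^{N_0}}|\Psi_0|_h^4+\log\int_{X^{N_1}}|\Psi_1|_h^4\leq2\mathcal M(h)+C.
\]
A term on the left is omitted if the corresponding $N_q$ is zero.
\end{cor}

\begin{proof}
Passing to an orthonormal basis divides $|\Psi_q|^2$ by $\det G_q(h)$. Hence
\[
\int_{X^{N_0}}|\Psi_0|_h^4=N_0!\,(\det G_0(h))^2\,I(E,h),
\]
and likewise for $E'$. Substitute this and \eqref{eq: anomaly} into Theorem \ref{thm: Main 2}.
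\end{proof}

For example, let $X$ be the round sphere of area one, let $E$ be the trivial line bundle, and let $h=e^{w/2}$. Then Corollary \ref{cor: Moser} becomes
\[
\log\int_Xe^w\omega\leq\frac1{16\pi}\int_X|\nabla w|^2\omega+\int_Xw\,\omega+C,
\]
which is the inequality of \cite{M}. Its constant $1/16\pi$ is optimal, so the coefficient of $\mathcal M$ in Corollary \ref{cor: Moser} is critical.

\section{Higher Dimensions}

In this section, $X$ has dimension $n\geq2$. We will show that rapidly oscillating metrics have large determinants.

We recall some standard facts about heat kernels \cite{G,CGT}. As $t\to0$, the pointwise trace of the heat kernel of $\Delta_h$ has an expansion $\sum_{j\geq0}\kappa_j(x)t^{j-n}$, in which $\kappa_j(x)$ is a universal expression in the jets of $\omega$ and $h$ at $x$. For $0<t\leq1$, the remainders are uniform over any family with injectivity radius bounded below and with uniform bounds on the curvature tensors and all their covariant derivatives. If
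\[
\Theta(t):=\sum_je^{-t\lambda_j}=\sum_{j=0}^nc_jt^{j-n}+\mathcal R(t),\qquad\mathcal R(t)=O(t),
\]
then $c_n=\int_X\kappa_n-h^0(E)$. The Mellin transform gives $\zeta(0)=c_n$ and
\begin{equation}\label{eq: Mellin}
\zeta'(0)=\sum_{j<n}\frac{c_j}{j-n}+\gamma c_n+\int_0^1\mathcal R(t)\frac{dt}t+\int_1^\infty\Theta(t)\frac{dt}t,
\end{equation}
where $\gamma$ is Euler's constant. These formulas are also valid for $n=1$.

For $\varphi\in C_c^\infty(\mathbb C^n,\mathbb R)$, let $\alpha(\varphi)$ be the integral of $\kappa_n$ for the trivial line bundle with metric $e^{-\varphi}$ over $(\mathbb C^n,\sqrt{-1}\sum dz_j\wedge d\overline z_j)$. The following lemma is proved in Appendix B.

\begin{lem}\label{lem: alpha}
If $n\geq2$, there is a function $\varphi$ supported in the unit ball with $\alpha(\varphi)>0$.
\end{lem}

\begin{thm}\label{thm: higher 2}
Let $(E,h_0)$ be a Hermitian holomorphic bundle over $X$. There are a constant $c>0$ and a uniformly bounded sequence of smooth functions $\varphi_m$ such that the metrics $h_m=h_0e^{-\varphi_m}$ satisfy
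\[
\log\detp\Delta_{h_m}\geq c\,m^{2n}\log m
\]
for all large $m$.
\end{thm}

\begin{proof}
Choose at least $c_1m^{2n}$ points of $X$ with mutual distances at least $10/m$, where $c_1>0$ is independent of $m$. Around each point, take holomorphic coordinates $z$ that differ from a chart of a fixed finite atlas by an affine map and in which $\omega=\sqrt{-1}\sum dz_j\wedge d\overline z_j$ at the origin. For large $m$, the balls $\{|z|\leq1/m\}$ are disjoint. Let $\varphi$ be as in Lemma \ref{lem: alpha}. Define $\varphi_m=\varphi(mz)$ on each ball and $\varphi_m=0$ elsewhere.

The operator $m^{-2}\Delta_{h_m}$ is the Laplacian of $h_m$ for the K\"ahler form $m^2\omega$. Let $\zeta_m$ and $\Theta_m$ be its zeta function and its sum over nonzero eigenvalues as above. Then
\begin{equation}\label{eq: scaling}
\log\detp\Delta_{h_m}=2\zeta_m(0)\log m-\zeta_m'(0).
\end{equation}

In the rescaled coordinates on each ball, the data $(m^2\omega,h_m)$ converge smoothly to $r$ copies of the flat model, uniformly in the ball chosen. So each ball contributes $r\alpha(\varphi)+o(1)$ to $\int\kappa_n$. Outside the balls we have $h_m=h_0$. The measure $\kappa_n\,d\Vol$ is unchanged by constant rescalings of $\omega$, so that region contributes $O(1)$. Therefore $\zeta_m(0)\geq c_2m^{2n}$ for some $c_2>0$ and all large $m$.

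The rescaled data have uniformly bounded geometry and volume $O(m^{2n})$. Hence all the terms in \eqref{eq: Mellin}, except possibly the last, are $O(m^{2n})$. The functions $\varphi_m$ are uniformly bounded, so the min-max principle gives $\lambda_j(\Delta_{h_m})\geq c_3\lambda_j(\Delta_{h_0})$ for all $j$ and $m$. By Weyl's law for $\Delta_{h_0}$, it follows that $\Theta_m(t)\leq C(m^2/t)^n$ for all $t>0$. Thus the last term is also $O(m^{2n})$. The theorem now follows from \eqref{eq: scaling}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop: flat}}

Let $\widetilde X$ be the universal cover of $X$, and let $p_t(x,y)$ be the heat kernel of the lift of $S$. For $0<t\leq1$, it satisfies the Gaussian estimate $|p_t(x,y)|\leq Ct^{-1}e^{-d(x,y)^2/Ct}$ (see \cite{CGT}). Every nontrivial deck transformation moves each point by at least a fixed distance, and the number of orbit points in a ball grows at most exponentially with the radius. So there is $c>0$ such that
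\[
\sum_{\delta\in\pi_1(X)\setminus\{1\}}|p_t(x,\delta x)|\leq Ce^{-c/t}
\]
for all $x$ and all $0<t\leq1$.

Let $\varrho:\pi_1(X)\to U(R)$ be the holonomy of $\mathcal F$. The heat kernel of $S\otimes\mathcal F$ is the sum over $\delta\in\pi_1(X)$ of $p_t(x,\delta y)\otimes\varrho(\delta)$, with the fibers of $S$ identified by the deck transformations. Since $|\tr\varrho(\delta)|\leq R$ and the Laplacian has no kernel,
\[
\Theta(t)=R\int_Xp_t(x,x)\,\omega+O(Re^{-c/t})=R\left(\frac{c_0}t+c_1+O(t)\right)
\]
for $0<t\leq1$. Here $c_0$, $c_1$, and the implied constants depend only on $(X,\omega)$ and our fixed choice of $S$. The last term in \eqref{eq: Mellin} is nonnegative, and the other terms are $O(R)$. Hence $\log\detp\Delta=-\zeta'(0)\leq C_0R$. \qed

\section{Computing the Sign of $\alpha$}

We prove Lemma \ref{lem: alpha}. Let $B=(\varphi_{i\overline j})$ be the complex Hessian of $\varphi$. By gauge invariance and scaling, $\kappa_n$ is a polynomial in the entries of $B$ and their derivatives. It is homogeneous of weight $2n$, where $B$ has weight $2$ and each derivative has weight $1$. In particular, $\alpha$ is invariant under dilations of $\mathbb C^n$, so it suffices to find a compactly supported $\varphi$.

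It also follows that $\alpha(\lambda\varphi)$ is a polynomial of degree at most $n$ in $\lambda$. Its coefficient of $\lambda^n$ involves no derivatives of $B$, so it can be read from the case of constant $B$. If $B$ is constant with eigenvalues $b_1,\dotsc,b_n$, Mehler's formula shows that the heat kernel on the diagonal is
\[
(2\pi t)^{-n}\prod_{j=1}^nQ(tb_j),\qquad Q(t)=\frac t{1-e^{-t}}.
\]
Let $\tau(B)$ be the coefficient of $t^n$ in $\prod_jQ(tb_j)$. It is enough to find $\varphi\in C_c^\infty$ with $\int\tau(B)>0$, since we can then multiply $\varphi$ by a large constant.

It is also enough to find a smooth periodic function $\varphi$ for which $\tau(B)$ has positive mean. Indeed, let $\chi\geq0$ be a nonzero function in $C_c^\infty$. The complex Hessian of $\chi(z)L^{-2}\varphi(Lz)$ is $\chi(z)B(Lz)+O(1/L)$. As $L\to\infty$, the corresponding integral of $\tau$ tends to $\int\chi^n$ times that mean.

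Let $x_j=\operatorname{Re}z_j$. Let $u$, $v$, and $f$ be smooth $1$-periodic functions on $\mathbb R$, where $u$ and $v$ have mean zero. Choose periodic functions $U$ and $V$ with $U''=4u$ and $V''=4v$. For a positive integer $L$, set
\[
\varphi=U(x_1)+L^{-2}f(x_1)V(Lx_2).
\]
Then $B=\diag\big(u(x_1),f(x_1)v(Lx_2),0,\dotsc,0\big)+O(1/L)$. As $L\to\infty$, the mean of $\tau(B)$ tends to
\[
J=\int_0^1\!\!\int_0^1[t^n]\ Q\big(tu(x)\big)\,Q\big(tf(x)v(y)\big)\,dx\,dy,
\]
where $[t^n]$ denotes the coefficient of $t^n$. The quantity $J$ is continuous under bounded pointwise limits of $u$, $v$, and $f$. So we may test its positivity on step functions.

Let $u=v$ be equal to $1$ on $(0,\frac12)$ and to $-1$ on $(\frac12,1)$, and let $f$ be equal to a constant $f_\pm$ where $u=\pm1$. Write $Q(t)=\frac t2+q(t)$, where
\[
q(t)=\frac t2\coth\frac t2=\sum_jq_jt^j
\]
is even. For even $j$, the coefficient $q_j$ is the $j$-th Bernoulli number divided by $j!$, so it is nonzero. We have
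\[
J=\frac12[t^n]\big(Q(t)\,q(f_+t)+Q(-t)\,q(f_-t)\big).
\]

Suppose that $n$ is even. The choice $f_+=f_-=0$ gives $J=q_n$, which is $1/12$ when $n=2$. If $n\geq4$, the identity $q^2=q-tq'+t^2/4$ shows that the choice $f_+=f_-=1$ gives $J=(1-n)q_n$. One of these two values is positive.

Suppose that $n\geq3$ is odd. The choices $(f_+,f_-)=(1,0)$ and $(0,1)$ give $J=q_{n-1}/4$ and $J=-q_{n-1}/4$. Again, one of these is positive. \qed

\end{document}
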